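# Segment graphs of bounded clique number have chromatic number $(\log\log n)^{O(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $n$ segments in the plane with clique number at most $\omega$ can be properly colored with $O_\omega((\log\log n)^{f(\omega)})$ colors. The best previous bound was $O_\omega(\log n)$, even for triangle-free families, and $\Omega(\log\log n)$ colors are known to be necessary. The same bound holds for pseudo-segments, for connected unions of boundedly many pseudo-segments, and for polygons with boundedly many sides.

## 1. Introduction

The chromatic number $\chi$ and the clique number of a family of sets are those of its intersection graph. Logarithms are in base 2.

Erdős asked whether triangle-free families of segments in the plane have bounded chromatic number. Pawlik et al. [14] showed that they do not: the graphs of Burling [3] give triangle-free families of $n$ segments with $\chi=\Omega(\log\log n)$. Since then there has been an exponential gap between the lower and upper bounds.

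- For segments, the best upper bound was $O_\omega(\log n)$. It is due to McGuinness [13] for $\omega=2$ and to Suk [17] in general. Rok and Walczak [16] extended it to $x$-monotone curves. See [18] for a recent account.
- Fox and Pach proved the bound $(\log n)^{O(\log\omega)}$ for curves with boundedly many pairwise crossings [7], and then for arbitrary curves [8].
- Bounds polynomial in $\log\log n$ were known only for special classes: boundaries of axis-parallel rectangles and subtree overlap graphs [10, 11], and triangle-free families of L-shapes [20].

Walczak [20] asked whether a double-logarithmic bound holds for triangle-free segment graphs, or for L-graphs of bounded clique number. Rok and Walczak [16] suggested that all string graphs (intersection graphs of curves) might satisfy a bound of the form $(\log\log n)^{f(\omega)}$. Abrishami et al. [1] showed that cliques and Burling graphs are the only obstructions to bounded chromatic number in string graphs, but the gap above remained. For boxes in $\mathbb R^3$, where Burling's construction left the same gap, Tomon [18] recently showed that the truth is $(\log n)^{1-o(1)}$.

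We show that for segments in the plane the truth is at the other end.

Let $\mathcal A$ be a finite family of *pseudo-segments*, that is, simple arcs in the plane any two of which have at most one common point. A *family of $k$-shapes* is a finite family of connected sets, each a union of at most $k$ arcs from one such $\mathcal A$.

**Theorem 1.** *For every $\omega$ there is $f(\omega)$ with the following property. For every $k$ there is $c(k,\omega)$ such that, for $n\ge16$, every family of at most $n$ $k$-shapes with clique number at most $\omega$ satisfies*
$$\chi\le c(k,\omega)\,(\log\log n)^{f(\omega)}.$$

**Corollary 2.** *Consider $n$ connected sets in the plane, in arbitrary position, each a union of at most $k$ segments and filled triangles. If their clique number is at most $\omega$, then $\chi=O_{k,\omega}((\log\log n)^{f(\omega)})$.*

Fix $\omega\ge2$. Together with the constructions in [14, 19], Corollary 2 shows that for $n$ segments with clique number at most $\omega$, the maximum chromatic number is $(\log\log n)^{\Theta(1)}$ and the minimum independence number is $n/(\log\log n)^{\Theta(1)}$. It answers both questions from [20] up to the exponent of $\log\log n$. We do not determine that exponent, and we do not settle the case of arbitrary curves.

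**Outline.** Informally, a family is *ruled* if it is crossed by a sequence of shapes that behave like parallel lines. Sections 3–5 show that a family whose chromatic number exceeds every power of $\log\log n$ has a ruled subfamily with the same property. Section 6 uses this to enlarge a clique one vertex at a time.

Several ideas come from earlier work. Iterated covers and the reduction to balls of radius 2 come from McGuinness [13] and Chudnovsky, Scott and Seymour [4]. We prove the quantitative versions that we need. The grouping into blocks in Section 6 follows McGuinness [12]. That $\log\log n$ should arise as the logarithm of the depth of a decomposition goes back to Krawczyk, Pawlik and Walczak [10].

## 2. Conventions and tools

### 2.1 Large and small sets

Theorem 1 is trivial for $\omega=1$. Suppose that it holds for $\omega-1$ and fails for $\omega$. Then for every $\nu\in\mathbb N$ there is $k$ for which there are arbitrarily large families of $k$-shapes with clique number at most $\omega$ and $\chi>(\log\log n)^\nu$, where $n$ is the size of the family. Choose such a family $F$ with $n$ so large that
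$$L=\log\log n$$
exceeds both $c(k,\omega-1)$ and a tower of 2s of height $k+\nu$. We will derive a contradiction.

To avoid tracking exponents, fix a non-principal ultrafilter on $\mathbb N$. All objects below depend on $\nu$, and all assertions are meant for almost all $\nu$ with respect to this ultrafilter.

A *constant* is a number independent of $\nu$. A quantity is *bounded* if it is at most an iterated exponential of $k$ of constant height. Bounded quantities are at most $L$. A reader interested in one fixed $k$ may read "bounded" as "constant".

A *scale* is a quantity $\Lambda\ge L$. Given a scale, a quantity is *small* if it is at most $\Lambda^c$ for some constant $c$, and *large* otherwise. A set $C\subseteq F$ is small or large according as $\chi(C)$ is. Thus $F$ is large at scale $L$. **All statements below hold at every scale.** The scale changes only once, in Section 6.

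When we say that all sets in a collection are small, we mean that the maximum of their chromatic numbers is small. We use the following facts freely.

- A union of a small number of small sets is small. So if a large set is split into a small number of classes, some class is large.
- Every large set has a large subset whose union is connected.
- The set $N[v]$ of members of $F$ that meet a given $v\in F$ is small, by the induction hypothesis.

### 2.2 The plane graph

The arcs used by $F$ form a plane graph $\Gamma$ with $O(k^2n^2)$ vertices, namely their ends and common points. We regard arcs as paths in $\Gamma$ and shapes as connected subgraphs of $\Gamma$. Two subgraphs *meet* if they share a vertex, and *miss* each other otherwise. The intersection graph of $F$ is a string graph.

Let $X_1,X_2,X_3$ be pairwise disjoint connected subgraphs. A *tripod* for them is a connected subgraph that misses all three and has a neighbor in each. Since $\Gamma$ has no $K_{3,3}$ minor:

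> **(P)** There are no three pairwise disjoint tripods for $X_1,X_2,X_3$.

### 2.3 Quoted results

**(T1)** There is a constant $\rho_0$ such that every string graph $G$ has a ball of radius $\rho_0$ with chromatic number at least $\chi(G)/3$. This is immediate from Davies's theorem [5] that string graphs have asymptotic dimension at most 2; see also [1, Section 1].

**(T2)** Outerstring graphs with clique number at most $\omega$ have chromatic number at most some $\xi=\xi(\omega)$ [16]. We use this in the following form. Let $X$ be a connected subgraph of a plane graph. A family of connected subgraphs that miss $X$ and each have a neighbor in $X$ has an outerstring intersection graph, as one sees by contracting $X$. So it is $\xi$-colorable if its clique number is at most $\omega$.

**(T3)** The sets $N[v]$, $v\in F$, have VC-dimension at most a constant. Indeed, a hereditary class of unbounded VC-dimension contains all bipartite, all co-bipartite, or all split graphs [2]. The last two cases are excluded by the clique number. The first is excluded because the 1-subdivision of $K_{3,3}$ is not a string graph. By the $\varepsilon$-net theorem [9], for every probability distribution $\lambda$ on $F$ there is a subset of its support, of size polynomial in $1/\varepsilon$, that intersects every $N[v]$ with $\lambda(N[v])\ge\varepsilon$.

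**(T4)** A connected planar graph $H$ with a rooted spanning tree has a tree-decomposition with $O(|V(H)|)$ nodes in which every bag is the vertex set of a union of at most three tree paths to the root. This is the standard construction from a triangulation and the dual spanning tree [6, 15].

## 3. Covers

**Lemma 3.** *Let $C$ be large, $m$ constant and $q$ bounded. For each $z\in C$ let $A(z),B(z)\subseteq F$ have size at most $m$. Suppose that for all $y\in\mathcal B=\bigcup_zB(z)$ the sets*
$$C_y=\{z\in C: y\text{ meets a member of }A(z)\}$$
*are small. Then there are $z_1,\dots,z_q\in C$ such that no member of $A(z_a)$ meets a member of $B(z_b)$ for $a\ne b$.*

*Proof.* Let $\varepsilon=1/(2mq^2)$. By the minimax theorem, one of the following holds.

1. Some distribution $\mu$ on $C$ has $\mu(C_y)\le\varepsilon$ for all $y\in\mathcal B$.
2. Some distribution $\lambda$ on $\mathcal B$ has $\lambda(\{y:z\in C_y\})\ge\varepsilon$ for all $z\in C$.

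In the second case, every $A(z)$ has a member $v$ with $\lambda(N[v])\ge\varepsilon/m$. By (T3), boundedly many sets $C_y$ cover $C$, which is impossible.

So the first case holds. Choose $z_1,\dots,z_q$ independently according to $\mu$. The probability of failure is at most $q^2m\varepsilon<1$. ∎

**Lemma 4.** *For every constant $p$ there is a constant $r=r(p)\ge p$ with the following property. Let $C$ be large and $q$ bounded. Let $s_1,\dots,s_r:C\to F$ be maps such that $s_i(z)$ meets $z$ for all $i$ and $z$. Then there are $z_1,\dots,z_q\in C$ and a set $\mathcal I$ of $p$ indices such that the subgraphs*
$$Z_a=z_a\cup\bigcup_{i\in\mathcal I}s_i(z_a)\qquad(1\le a\le q)$$
*are pairwise disjoint.*

*Proof.* We may assume $q>\omega$. Apply Lemma 3 with $A(z)=\{z\}$ and $B(z)=\{z,s_1(z),\dots,s_r(z)\}$. This gives a sequence, of any prescribed bounded length, in which $z_a$ misses $z_b$ and all $s_i(z_b)$ for $a\neq b$. In particular, $s_i(z_a)\ne s_j(z_b)$ for $a\ne b$. By Ramsey's theorem, there is a subsequence $z_1,\dots,z_q$ for which
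$$E=\{(i,j):s_i(z_a)\text{ meets }s_j(z_b)\}$$
is the same for all $a<b$. No pair $(i,i)$ belongs to $E$, since that would give a clique of size $q$.

Color a pair $i<j$ red if $(i,j)\in E$, otherwise blue if $(j,i)\in E$, and otherwise white. A red set $i_1<\dots<i_{\omega+1}$ would give the clique $s_{i_1}(z_1),\dots,s_{i_{\omega+1}}(z_{\omega+1})$. A blue set would give a clique with the $z_a$ in reverse order. So if $r$ is the Ramsey number $R(\omega+1,\omega+1,p)$, there is a white set $\mathcal I$ of size $p$, as required. ∎

A *cover* of $D\subseteq F$ is a pair $(x,s)$, where $x\in F$ misses all members of $D$, and $s:D\to F$ is a map such that $s(z)$ meets both $z$ and $x$. The cover is *in $C$* if $x$ and all $s(z)$ belong to $C$.

**Lemma 5.** *Every large $C$ has a large subset with a cover in $C$.*

*Proof.* Let $\rho$ be the least integer such that the intersection graph of every large subset of $C$ has a large ball of radius $\rho$. It exists by (T1), and $\rho\ge2$. If $\rho=2$, then the shapes at distance exactly 2 from some $x\in C$ form a large set, and we are done.

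Suppose $\rho\ge3$. Choose a large $C_0\subseteq C$ in which all balls of radius $\rho-1$ are small. For $i=1,2,3$, choose $x_i\in C_{i-1}$ such that the set $C_i$ of shapes at distance exactly $\rho$ from $x_i$ in $C_{i-1}$ is large.

For $z\in C_3$ and each $i$, fix a shortest path from $x_i$ to $z$ in $C_{i-1}$, and let $p_i(z)$ be its second member. Let $A(z)$ consist of the last $\rho-1$ members of each of the three paths. If $y\in C_0$ meets a member of $A(z)$, then $z$ is within distance $\rho-1$ of $y$. So for each $y\in C_0$, the set of such $z$ is small.

We may therefore shrink $C_3$, keeping it large, so that every $x_i$ misses all members of every $A(z)$. Since $N[x_i]$ is small, we may also assume that for each $i$ the shapes $p_i(z)$ are pairwise equal or disjoint.

Apply Lemma 3 with $q=3$ and $B(z)=A(z)\cup\{p_1(z),p_2(z),p_3(z)\}$. For $a\ne b$ we have $p_i(z_a)\ne p_i(z_b)$, because $p_i(z_a)$ meets a member of $A(z_a)$. Hence these two shapes are disjoint. For $i<j$, the shapes $x_j$ and $p_j(z_b)$ belong to $C_i$, so they miss $x_i$ and all $p_i(z_a)$.

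Thus the three subgraphs $\bigcup B(z_a)$ are pairwise disjoint, and each contains a tripod for $x_1,x_2,x_3$. This contradicts (P). ∎

## 4. Separating a cover from later covers

An *interval assignment* on $D\subseteq F$ gives each $v\in D$ a nonempty finite interval of integers $I(v)$, so that $I(u)\cup I(v)$ is an interval whenever $u$ meets $v$.

We say that $D$ is *ruled by $C$* if it has an interval assignment, and there are shapes $y_i\in C$, such that $v$ meets $y_i$ whenever $i\in I(v)$. We call $C$ *unruled* if all subsets of $C$ that are ruled by $C$ are small. Subsets of an unruled set are unruled.

Let $W$ be a union of arcs. A *$W$-chord* of a shape $u$ is a subpath of an arc of $u$ that has both ends in $W$, has at least one internal vertex, and has no internal vertex in $W$.

**Lemma 6.** *Let $C$ be unruled, and let $W$ be a union of boundedly many arcs. Then the members of $C$ that meet $W$, or meet a $W$-chord of a member of $C$, form a small set.*

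*Proof.* The members of $C$ that meet $W$ form a small set. Color them properly with a small number of colors, and number the arcs of each. Partition $V(W)$ into boundedly many disjoint paths, called cells, each contained in one of the arcs of $W$.

An arc containing a chord is not one of the arcs of $W$, so it meets each cell at most once. Hence the two ends of a chord lie in different cells. Define the *type* of a chord of $u$ to consist of the color of $u$, the number of the arc, and this pair of cells. The number of types is small. A shape has at most one chord of each type, so chords of the same type are pairwise disjoint.

Fix a type, with cells $E,E'$. List its chords as $Q_0,\dots,Q_m$ in their cyclic order in the annulus between $E$ and $E'$. A connected subgraph that misses $E\cup E'\cup Q_0$ meets a set of consecutive chords among $Q_1,\dots,Q_m$. So the members of $C$ that miss $W\cup Q_0$ and meet some $Q_i$ are ruled by $C$, with $I(v)=\{i:v\text{ meets }Q_i\}$. They form a small set, and so do the members meeting $Q_0$. Taking the union over all types proves the lemma. ∎

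The next lemma is the only place where the size of $F$ matters.

**Lemma 7.** *Let $C$ be large and unruled, with a cover $(x,s)$. Then there is a large $C'\subseteq C$ with the following property.*

> **(∗)** *For every large $D\subseteq C'$ with a cover $(u,w)$ in $C'$, there are a large $D'\subseteq D$ and a subpath $Y$ of an arc such that, for all $z\in D'$, the path $Y$ meets $w(z)$ and misses both $z$ and $s(z)$.*

*Proof.* Since $N[x]$ is small, we may shrink $C$ so that the members of $S=\{s(z):z\in C\}$ are pairwise disjoint. Let $H$ be the union of $x$ and all members of $S\cup C$. It is a connected plane graph.

**Step 1: a tree-decomposition.** A *piece* is a component of the graph obtained from some $z\in C$ by deleting the vertices of $\bigcup S$. Each piece misses the connected graph $x\cup\bigcup S$ and has a neighbor in it. The pieces have clique number at most $\omega$, so by (T2) they can be properly colored with colors $2,\dots,\xi+1$.

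The *parts* are the shape $x$, of rank 0, the members of $S$, of rank 1, and the pieces, ranked by their colors. Parts of equal rank are disjoint. Each part is contained in a shape and is a union of at most $k^2$ subpaths of arcs. For a piece of $z$ this holds because each maximal subpath of an arc of $z$ in it either is the whole piece or contains a vertex of another arc of $z$.

Build a spanning tree of $H$ as follows. Start with a rooted spanning tree of $x$, and process the other parts in order of rank. If a part has no vertex in the current tree, it is a piece, and we first attach it by an edge to $\bigcup S$. Then extend the tree along edges of the part until it contains all vertices of the part.

The parent of a vertex is added with the same part or with a part of lower rank. So the vertices of any path to the root are covered by at most one part of each rank. By (T4), $H$ has a tree-decomposition, with tree $\mathcal T$ of size $O(k^2n^2)$, in which every bag is covered by at most $3(\xi+2)$ parts.

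In particular, the members of $C$ meeting any one bag have chromatic number at most some small $\beta$. More generally:

> **(1)** For any $M\ge1$ nodes, the members of $C$ meeting their bags have chromatic number at most $\beta(1+\log M)$.

To see this, choose a node whose removal leaves at most $M/2$ of the given nodes in each component. Spend $\beta$ colors on the shapes meeting its bag. Then recurse in the components, using the same further colors in all of them.

**Step 2: regions.** We construct sets of nodes $\emptyset=U_0\subset U_1\subset\dots\subset U_d=V(\mathcal T)$. A *region of depth $\tau$* is a component of $\mathcal T-U_\tau$. Its *boundary nodes* are its neighbors in $U_\tau$.

To get $U_{\tau+1}$, add to $U_\tau$ a centroid of each region $R$ of depth $\tau$. If $R$ has two boundary nodes, also add the node nearest to the centroid on the path between them. Call these one or two nodes the *splitting nodes* of $R$. By induction, every region has at most two boundary nodes. Region sizes at least halve at each step, so $d=O(\log(kn))$ and $\log d$ is small.

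A subgraph of $H$ *lies in* $R$ if all nodes whose bags meet it belong to $R$. The following facts are immediate from the definition of a tree-decomposition.

- **(a)** A connected subgraph that misses the bags of all nodes in $U_\tau$ lies in a region of depth $\tau$.
- **(b)** Subgraphs lying in different regions of the same depth are disjoint.
- **(c)** If a connected subgraph meets a subgraph lying in $R$, then it either lies in $R$ or meets the bag of a boundary node of $R$.

The *level* $t(v)$ of $v\in C$ is the least $\tau$ such that $v$ meets the bag of a node in $U_\tau$.

A region is *special for $u\in C$* if an end of one of the arcs of $u$ lies in it. At each depth, at most $2k$ regions are special for $u$. The region of depth 0 is special, and every region contained in a non-special region is non-special.

**Step 3: choosing $C'$.** For $1\le\tau\le d$, let $V_\tau$ be the set of $v\in C$ such that either

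- $t(v)=\tau$, or
- $v$ lies in a region $R$ of depth $\tau$ and meets some $u\in C$ for which $R$ is not special.

We claim that all $V_\tau$ are small. By (b), it suffices to bound the contribution of one region in each case.

A shape of level $\tau$ lies in a region of depth $\tau-1$ and meets the bag of one of its splitting nodes. So these shapes form a small set.

Now fix a region $R$ of depth $\tau$. Let $W$ be a union of boundedly many arcs that contains the bags of its boundary nodes. Suppose that $v$ lies in $R$, misses $W$, and shares a vertex $p$ with an arc $e$ of a shape $u$ for which $R$ is not special. Follow $e$ from $p$ in either direction. We must meet $W$, since otherwise (c) would put an end of $e$ in $R$. Hence $v$ meets a $W$-chord of $u$. Lemma 6 now proves the claim.

Let $J(v)$ be the maximal interval of integers ending at $t(v)$ such that $v\in V_\tau$ for all $\tau\in J(v)$. Every finite interval of positive integers has a unique element of maximum 2-adic valuation. Let $\pi(v)$ be this element of $J(v)$.

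There are at most $1+\log d$ possible valuations. So there is a large $C'\subseteq C$ on which the valuation of $\pi(v)$ is the same. Applying uniqueness to the interval $J(v)\cup J(v')$ gives:

> **(2)** If $v,v'\in C'$ and $J(v)\cap J(v')\ne\emptyset$, then $\pi(v)=\pi(v')$.

**Step 4: verifying (∗).** Let $D$ and $(u,w)$ be as in (∗). The regions special for $u$ have at most $4kd$ splitting nodes in total. By (1), the shapes meeting their bags form a small set. Discard these shapes from $D$, and pass to a large subset with connected union.

Whenever this union lies in a special region, it also lies in a region of the next depth. There are no regions of depth $d$. So it lies in a region $R$, of some depth $\sigma\ge1$, that is not special for $u$. Put
$$\tau^*=\max\Bigl(\sigma,\ \max_{z\in D}t(w(z))\Bigr).$$

We claim that $\{z\in D:t(z)\le\tau^*\}$ is small. It is empty if $\tau^*=\sigma$. Otherwise choose $z_0\in D$ such that $w_0=w(z_0)$ has level $\tau^*$. By (a) and (b), $w_0$ lies in $R$. For $\sigma\le\tau<\tau^*$, it therefore lies in a region of depth $\tau$ that is not special for $u$. Since $w_0$ meets $u$, we get $[\sigma,\tau^*]\subseteq J(w_0)$.

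Every $z\in D$ with $t(z)\le\tau^*$ thus has $t(z)\in J(z)\cap J(w_0)$. By (2), all these shapes belong to the single small set $V_{\pi(w_0)}$. This proves the claim.

Discard these shapes, and again pass to a large subset with connected union. It lies in a region $R^*$ of depth $\tau^*$. No $w(z)$ lies in $R^*$, because $t(w(z))\le\tau^*$. By (c), each $w(z)$ meets the bag of one of the at most two boundary nodes of $R^*$.

These bags are covered by boundedly many subpaths of arcs, each contained in a part. One of these subpaths, $Y$, meets $w(z)$ for a large set of $z$. Discard those $z$ that meet the shape containing this part, and let $D'$ be the remaining set. Then $Y$ misses every $z\in D'$.

The part is not $x$, since $w(z)\in C$ misses $x$. If it is a piece, it misses all members of $S$. If it is a member of $S$, it misses $z$, so it differs from $s(z)$ and hence misses $s(z)$. In both cases $Y$ misses $s(z)$ for all $z\in D'$. ∎

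## 5. Finding a ruled subfamily

**Proposition 8.** *Every large $C$ has a large subset that is ruled by $C$.*

*Proof.* Suppose that $C$ is large and unruled. We will contradict (P).

**Step 1: a sequence of covers.** Let $r=r(4)$ be given by Lemma 4. We construct large sets $C=C_0\supseteq C_1\supseteq\dots\supseteq C_r$, where $C_j$ has a cover $(x_j,s_j)$ in $C_{j-1}$ and satisfies (∗) with $s=s_j$.

Given $C_{j-1}$, Lemma 5 provides a large $D\subseteq C_{j-1}$ with a cover $(x_j,s_j)$ in $C_{j-1}$. For each $i<j$ in turn, apply property (∗) of $C_i$ to this cover. This shrinks $D$ and gives a path $Y_{ij}$. Finally, apply Lemma 7 to $D$ and $(x_j,s_j)$ to get $C_j$.

Since $s_h(z)\in C_j$ for $h>j$, the following hold for all $z\in C_r$.

- $x_j$ meets $s_j(z)$, and misses $z$ and all $s_h(z)$ with $h>j$.
- For $i<j$, the path $Y_{ij}$ meets $s_j(z)$, and misses $z$, $s_i(z)$, and all $s_h(z)$ with $h>j$.

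Consider the arcs of the $x_j$ and the paths $Y_{ij}$. Cut them at all their ends and at all common vertices of two distinct arcs involved, making each cut vertex a one-vertex path. This gives boundedly many pairwise disjoint subpaths of arcs, such that the vertex set of each $x_j$ and each $Y_{ij}$ is a union of some of them.

By pigeonhole, we may shrink $C_r$ and replace each $x_j$ and each $Y_{ij}$ by one of these subpaths, preserving the two properties above. Now any two of them are equal or disjoint.

Apply Lemma 4 with a sufficiently large bounded $q$, and rename the four resulting indices $1,2,3,4$ in increasing order. We get pairwise disjoint subgraphs
$$Z_a=z_a\cup s_1(z_a)\cup s_2(z_a)\cup s_3(z_a)\cup s_4(z_a)$$
and the five paths below. In the table, $z$ and $s_i$ stand for $z_a$ and $s_i(z_a)$, for any $a$.

| path | meets | misses |
|---|---|---|
| $A=x_1$ | $s_1$ | $z,s_2,s_3,s_4$ |
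| $B=Y_{12}$ | $s_2$ | $z,s_1,s_3,s_4$ |
| $P=Y_{13}$ | $s_3$ | $z,s_1,s_4$ |
| $Q=Y_{23}$ | $s_3$ | $z,s_2,s_4$ |
| $M=Y_{34}$ | $s_4$ | $z,s_3$ |

The table shows that these paths are distinct, and hence disjoint, except that possibly $P=Q$. In that case we treat $P$ and $Q$ as one path.

**Step 2: making the intersections consecutive.** Let $X$ be one of these paths. No $Z_a$ contains the whole arc containing $X$, because the other subgraphs $Z_b$ also meet $X$. So $Z_a$ has at most $5k$ vertices on $X$. List them, with repetitions if necessary, as $p_1(a),\dots,p_{5k}(a)$, where $p_1(a)$ lies on the shape in the "meets" column.

Color each pair $a<b$ by the relative order of $p_i(a)$ and $p_j(b)$ along $X$, for all $i,j$ and all five paths $X$. The number of colors is bounded. By Ramsey's theorem and the choice of $q$, there are 15 indices, renamed $0,\dots,14$ in increasing order, all of whose pairs have the same color.

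Orient $X$ so that $p_1(0)<\dots<p_1(14)$. If $0<a<14$ and $p_1(0)<p_i(a)<p_1(14)$, then homogeneity gives
$$p_1(a-1)<p_i(a)<p_1(a+1).$$
Replace $X$ by its subpath strictly between $p_1(0)$ and $p_1(14)$. For each of the seven odd indices $a$, let $X^a$ be the subpath strictly between $p_1(a-1)$ and $p_1(a+1)$. The paths $X^a$ are pairwise disjoint, we have $Z_a\cap X\subseteq X^a$, and the table still holds for these $a$.

Let $Z_a^+$ be the union of $Z_a$ and the paths $X^a$ for all five $X$. These seven subgraphs are pairwise disjoint.

**Step 3: tripods.** We claim that each $Z_a^+$ contains a tripod for $A,B,X$ for some $X\in\{P,Q,M\}$. Three of the seven then use the same $X$, which contradicts (P).

Fix $a$. In $Z_a^+$, contract each $X^a$ to a vertex, also called $X$. Let $G$ be the component containing $z$ after deleting $A$ and $B$. It contains $s_3$ and $s_4$, and hence $P,Q,M$. Let $G^+$ consist of $G$, the vertices $A,B$, and the edges joining them to $G$. It is connected, through $s_1$ and $s_2$.

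Suppose that some $A$–$B$ path in $G^+$ avoids a vertex $X\in\{P,Q,M\}$. Its interior lies in a component of $G-X$. This component is adjacent to $A$, $B$ and $X$, so it gives the required tripod.

Otherwise every $A$–$B$ path in $G^+$ contains $P$, $Q$ and $M$. Fix such a path $\gamma$, directed from $A$ to $B$.

- There is a path in $s_1\cup z\cup s_4$ from $A$ to $M$, and it avoids $P$ and $B$. So $M$ precedes $P$ on $\gamma$, since otherwise we could continue along $\gamma$ to $B$ and avoid $P$.
- There is a path in $s_4\cup z\cup s_2$ from $M$ to $B$, and it avoids $Q$ and $A$. In the same way, $Q$ precedes $M$ on $\gamma$.

Now follow $\gamma$ from $A$ to $Q$, then $s_3$ from $Q$ to $P$, and then $\gamma$ from $P$ to $B$. This walk avoids $M$, a contradiction. ∎

## 6. Growing a clique

A *coordinate* on $C$ is an interval assignment $I$ such that the sets $\{v\in C:i\in I(v)\}$, $i\in\mathbb Z$, are all small. A clique is *fat* in $I$ if the intervals of its members have at least three common elements.

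**Proposition 9.** *Let $j\ge1$ be a constant. At every scale, for every large $C$ and every constant number of coordinates on $C$, there is a clique of size $j$ in $C$ that is fat in all these coordinates.*

*Proof.* For a coordinate $I$, the shapes with $|I(v)|\le2$ form a small set. Indeed, split them according to $\min I(v)$ modulo 3. Within one class, shapes that meet have the same $\min I(v)$.

So we may assume that all intervals in all given coordinates have at least three elements. This settles $j=1$. Assume the proposition for $j$. We prove it for $j+1$ at a scale $\Lambda$.

**Step 1.** *Every large $C^*\subseteq C$ contains a clique $K$ of size $j$ that is fat in the given coordinates, and a large set $D^*$ whose members miss all members of $K$, with a map $s:D^*\to C^*$ such that $s(z)$ meets $z$ and all members of $K$.*

By Proposition 8, some large $D\subseteq C^*$ is ruled by $C^*$, say with intervals $I(v)$ and shapes $y_i$. Write $\chi(D)=\Lambda^e$, so that $e$ exceeds every constant, and put
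$$\Lambda'=\Lambda^{\sqrt e}.$$
Then $\Lambda'$ is large at scale $\Lambda$, and $D$ is large at scale $\Lambda'$. Also, $\chi(N[y_i])\le\Lambda'$ for all $i$.

Greedily partition $\mathbb Z$ into consecutive intervals $B_1,\dots,B_m$ so that the sets
$$D_h=\{v\in D:\min I(v)\in B_h\}$$
satisfy $\chi(D_h)\le2\Lambda'$ for all $h$, and $\chi(D_h)\ge\Lambda'$ for $h<m$. Define a new interval assignment on $D$ by
$$I'(v)=\{h:B_h\cap I(v)\ne\emptyset\}.$$
If $h\in I'(v)$, then $v\in D_h$ or $\min B_h\in I(v)$. Such shapes have chromatic number at most $3\Lambda'$. So $I'$ is a coordinate at scale $\Lambda'$. The given coordinates remain coordinates at this larger scale.

By the induction hypothesis at scale $\Lambda'$, the set $D$ contains a clique $K$ of size $j$ that is fat in $I'$ and in the given coordinates. Choose $h$ with $h-1,h,h+1\in I'(v)$ for all $v\in K$. Then $B_h\subseteq I(v)$ for all $v\in K$.

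For $z\in D_h$, the shape $s(z)=y_{\min I(z)}$ therefore meets $z$ and all members of $K$. Since $h<m$, the set $D_h$ is large at scale $\Lambda$. Discarding the shapes that meet a member of $K$ gives $D^*$. From now on we work at scale $\Lambda$.

**Step 2: iteration.** Let $r$ be a sufficiently large constant, and put $C_0=C$. For $i=1,\dots,r$, apply Step 1 to $C_{i-1}$. We get a clique $K_i=\{x_{i,1},\dots,x_{i,j}\}$, a map $s_i$, and a large set $C_i$, which we shrink as follows before continuing.

For each coordinate, let $[a_i,b_i]$ be the intersection of the intervals of $K_i$. Discard the shapes whose interval contains an integer within distance 3 of $a_i$ or $b_i$. Each remaining interval is *left of*, *inside*, or *right of* $[a_i,b_i]$. Pass to a large subset on which this position is the same, in each coordinate. Call the list of these positions the *type* of $i$.

After the last round, shrink $C_r$ so that for all $i<i'$ the set
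$$E_{ii'}=\{c:s_i(z)\text{ meets }x_{i',c}\}$$
does not depend on $z\in C_r$. By pigeonhole and Ramsey's theorem, there are $r(3)$ indices of the same type on which $E_{ii'}$ is always the same set $E$. Here $r(3)$ is from Lemma 4. Keep only these indices.

We claim that $E=\{1,\dots,j\}$. Suppose $c\notin E$. The shapes $x_{i,c}$ are pairwise disjoint and miss all $z\in C_r$. The shape $s_i(z)$ meets $x_{i,c}$. It misses $x_{i',c}$ for $i'>i$ because $c\notin E$, and for $i'<i$ because $s_i(z)\in C_{i'}$. Lemma 4 with $p=q=3$ then gives three disjoint tripods for three of the shapes $x_{i,c}$. This contradicts (P).

**Step 3: the larger clique.** Take two of the remaining indices $i<i'$ and any $z\in C_r$, and put $w=s_i(z)$. Then $w$ meets $z$ and all members of $K_i\cup K_{i'}$. Since the members of $K_{i'}$ miss $z$, we have $w\notin K_{i'}$. So $K_{i'}\cup\{w\}$ is a clique of size $j+1$. We check that it is fat in each given coordinate $I$, according to the common position for $i$ and $i'$.

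*Inside.* Here $I(z)\subseteq[a_{i'}+4,b_{i'}-4]$, so $I(w)$ contains a point of $[a_{i'}+3,b_{i'}-3]$. As $|I(w)|\ge3$, it shares at least three points with $[a_{i'},b_{i'}]$.

*Right.* The shape $w$ meets the member of $K_i$ whose interval ends at $b_i$, so $\min I(w)\le b_i+1$. Since $K_{i'}\subseteq C_i$, we have $a_{i'}>b_i+3$. Since $w$ meets $z\in C_{i'}$, we have $\max I(w)>b_{i'}$. Hence $I(w)\supseteq[a_{i'},b_{i'}]$, which has at least three elements.

*Left.* This is symmetric to the previous case. ∎

**Proof of Theorem 1.** The family $F$ of Section 2.1 is large at scale $L$. Proposition 9, with $j=\omega+1$ and no coordinates, gives a clique of size $\omega+1$ in $F$. This contradiction completes the induction on $\omega$. ∎

**Proof of Corollary 2.** Replace each set by a small polygonal neighborhood with $O(k^2)$ sides. This preserves the intersection graph, and intersecting sets now have a common interior point. Fix one such point for each intersecting pair. Open up any holes by thin slits that avoid these points, and perturb so that no two sides are collinear. We get simple polygons with $O(k^2)$ sides and the same intersection graph.

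Chains under containment are cliques, so the polygons can be partitioned into at most $\omega$ antichains. Within an antichain, two polygons meet exactly when their boundaries do. The boundaries form a family of $O(k^2)$-shapes, and Theorem 1 applies. ∎

## 7. Open problems

The exponent $f(\omega)$ given by this proof is presumably far from optimal. In particular, it remains open whether $O(\log\log n)$ colors suffice for triangle-free families of segments.

It also remains open whether Theorem 1 holds for all string graphs. In that generality the exponent must be at least $\omega-1$ [11]. The main obstacle to extending our proof is Lemma 6, which uses the fact that a chord cannot have both ends on the same arc of $W$.
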